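\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\X}{\mathbb{X}_\kappa}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sk}{\mathsf{s}}
\newcommand{\ck}{\mathsf{c}}
\newcommand{\Teich}{\mathrm{Teich}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{remark}{Remark}

\title{Continuous extensions of Cauchy-compact $2+1$ vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

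\begin{document}
\maketitle

\begin{abstract}
In its $C^0$ formulation, strong cosmic censorship predicts that the maximal
development of generic vacuum initial data cannot be enlarged, even by a
Lorentzian metric which is only continuous. We prove this in dimension $2+1$,
for every cosmological constant and every closed oriented Cauchy surface of
genus at least two. We also find all the exceptions: a continuous extension
exists exactly when one of the measured laminations attached to the spacetime
has a closed leaf. The method resembles that of Brunswic's BTZ-extensions, where a point
added to a spacetime is recovered from its chronological future. In every
dimension at least three, it shows that a globally hyperbolic spacetime of
constant curvature which has a continuous extension has an analytic one, and
that spatially compact quotients of the Milne universe have none.
\end{abstract}

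\tableofcontents

\section{Introduction}
\subsection{Context and main result}

Let $n\geq2$ and $\kappa\in\{-1,0,1\}$. Denote by $\X$ the simply connected
complete Lorentzian manifold of dimension $n+1$ and constant curvature $\kappa$.
For $\kappa=0$ this is Minkowski space $\RR^{1,n}$. For $\kappa=1$ it is de~Sitter
space, the quadric $\langle x,x\rangle=1$ of $\RR^{1,n+1}$. For $\kappa=-1$ it is
the universal cover of the anti-de~Sitter quadric $\langle x,x\rangle=-1$ of
$\RR^{2,n}$. We refer to $\RR^{1,n}$ and to these quadrics as the {\it linear
models}. In them, the geodesic issued from $q$ with unit timelike velocity $u$ is
\begin{equation}\label{eq:geod}
 \exp_q(tu)=\ck(t)\,q+\sk(t)\,u,
\end{equation}
where $(\ck(t),\sk(t))$ stands for $(\cos t,\sin t)$, $(1,t)$ or
$(\cosh t,\sinh t)$ according as $\kappa$ is $-1$, $0$ or $1$.

Manifolds are Hausdorff and second countable. A {\it spacetime} is a connected
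manifold of dimension at least three with a smooth time-oriented Lorentzian
metric. We write $\leq$ and $\ll$ for its causal and chronological relations, and
$J^\pm$, $I^\pm$ for the corresponding futures and pasts \cite{ON83}.

\subsubsection*{Einstein's equation and geometrical structures}

In dimension $2+1$, the vacuum Einstein equation with cosmological constant
$\Lambda$ says that the curvature is constant, equal to $\Lambda$. After scaling,
$\Lambda=\kappa\in\{-1,0,1\}$. A solution $M$ is then locally isometric to $\X$,
so it has a developing map $\D:\widetilde M\to\X$ and a holonomy $\rho$.

Fix a closed oriented surface $\Sigma$. Let $\I_\kappa(\Sigma)$ be the set of
smooth vacuum initial data on $\Sigma$, that is, of pairs formed by a Riemannian
metric and a second fundamental form which satisfy the Gauss--Codazzi equations
of $\X$. We give it the $C^\infty$ topology. By the theorem of Choquet-Bruhat and
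Geroch \cite{CBG69}, each such pair has a unique maximal globally hyperbolic
development. These developments are the {\it Cauchy-maximal} spacetimes of
curvature $\kappa$ with Cauchy surface $\Sigma$.

\subsubsection*{Laminations and Mess Theorem}

Assume that $\Sigma$ has genus at least two. Its Cauchy-maximal spacetimes were
classified by Mess \cite{Mes07} for $\kappa\leq0$, and by Mess and Scannell
\cite{Sca99} for $\kappa=1$. Benedetti and Bonsante \cite{BB09a,BB09b} treat the
three cases together. When $\kappa\geq0$, timelike geodesics are complete in
exactly one time direction, which we agree to call the future. The moduli space
$\M_\kappa(\Sigma)$ of marked Cauchy-maximal spacetimes is then
\begin{itemize}
\item the tangent bundle of the Teichm\"uller space $\Teich(\Sigma)$ if $\kappa=0$;
\item the space of complex projective structures on $\Sigma$ if $\kappa=1$;
\item the product $\Teich(\Sigma)\times\Teich(\Sigma)$ if $\kappa=-1$.
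\end{itemize}
In each case a spacetime is also determined by a hyperbolic metric on $\Sigma$
together with a measured geodesic lamination, possibly zero, which describes its
big bang. We call it the {\it past lamination}. When $\kappa=-1$ there is a big
crunch as well, and reversing time gives a {\it future lamination}. The two are
the bending laminations of the convex core. By the {\it laminations of $M$} we
mean the past one if $\kappa\geq0$ and both if $\kappa=-1$.

\subsubsection*{Continuous extensions and strong cosmic censorship}

A Cauchy-maximal spacetime may still sit inside a larger one, in which the initial
data no longer predict everything.

\begin{defi}[Continuous extension]
A continuous extension of a spacetime $M$ is a smooth isometric embedding of $M$
onto a proper open subset of a connected manifold $M'$ endowed with a continuous
Lorentzian metric. If there is none, $M$ is $C^0$-inextendible.
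\end{defi}

No field equation, causality condition or time orientation is required of $M'$.
Penrose's strong cosmic censorship conjecture asserts that generic initial data
have an inextendible development. The statement gets stronger as less regularity
is asked of the extension, and the $C^0$ formulation is the strongest of the usual
ones. Curvature, geodesics and holonomy are not available in $M'$, which makes
continuous extensions hard to exclude.

\subsubsection*{Main result and earlier inextendibility theorems}

The closest results known to us are the following.
\begin{itemize}
\item Sbierski \cite{Sbi18a,Sbi18b} proved that the Minkowski and Schwarzschild
spacetimes are $C^0$-inextendible. Galloway, Ling and Sbierski \cite{GLS18} did
the same for timelike complete globally hyperbolic spacetimes. Incomplete
examples with large symmetry groups have followed, among them Kasner spacetimes
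\cite{Mie24} and warped product black holes \cite{Mos26}. In the other direction,
Dafermos and Luk \cite{DL17} showed that the $C^0$ formulation fails near the Kerr
solution, provided the Kerr exterior is stable.
\item Galloway and Ling \cite{GL17} extended continuously the simply connected
Milne-like cosmologies through their big bang. Sbierski \cite{Sbi23} ruled this
out for a class of other simply connected Friedmann models.
\item For a class of expanding singularities, Chru\'sciel and Klinger \cite{CK18}
excluded extensions with compact boundary, and showed that any other boundary is
lightlike almost everywhere. This leaves open the lightlike boundaries, which are
the ones at stake here.
\item Among metrics of constant curvature, enlarging a spacetime is a question
about the action of the holonomy on the horizon of the universal cover. That
action was studied by Mess \cite{Mes07}, and by Ishibashi, Koike, Siino and Kojima
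\cite{IKSK96}, who obtained the analytic inextendibility of compact hyperbolic
universes.
\end{itemize}
We settle the $C^0$ formulation for $2+1$ vacuum gravity in higher genus, and
determine the exceptional set.

\begin{theo}\label{theo:main}
Let $\Sigma$ be a closed oriented surface of genus at least two and let
$\kappa\in\{-1,0,1\}$.
\begin{enumerate}[(a)]
\item A spacetime of $\M_\kappa(\Sigma)$ has a continuous extension if and only if
one of its laminations has a closed leaf.
\item These spacetimes form a dense subset of $\M_\kappa(\Sigma)$ contained in a
countable union of proper closed analytic subsets. In particular this subset is
meagre and has measure zero.
\item The initial data whose maximal development is $C^0$-inextendible contain a
dense $G_\delta$ subset of $\I_\kappa(\Sigma)$.
\end{enumerate}
\end{theo}

All these spacetimes are incomplete, and their curvature is constant. The
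obstruction is therefore not a blow-up: it is the recurrence of the leaves of the
lamination. By (b), ``generic'' cannot be improved to ``open and dense'' in the
moduli space. The remaining genera were already understood. On the sphere the only
solution is de~Sitter space, to which \cite{GLS18} applies. On the torus the
generic solution is a quotient of the metric \eqref{eq:misner} below and extends
analytically. We make no claim about the conjecture for general vacuum data in
dimension $3+1$.

\subsubsection*{Strategy of the proof}

The main idea has an analogue in Brunswic's work on BTZ-extensions \cite{Bru21}. There
a flat spacetime is enlarged by lightlike singular lines, along which the metric
gives no information. Brunswic controls an added point through its chronological
future, which lies in the regular part. He sends the point to the infimum of the
image of its future in the model space, and uses the causal order to prove that
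this map is injective and continuous and that the resulting gluings are Hausdorff
\cite[Proposition 1.8 and Lemma 2.12]{Bru21}. The description of ideal points by
their futures goes back to Geroch, Kronheimer and Penrose \cite{GKP72}.

Our first step, in section \ref{sec:windows}, applies a similar idea to the boundary of
an arbitrary continuous extension. We have no local model for the added points.
However, the order argument needs only that the light cones of a chart lie in a
fixed sharp cone, and continuity of the metric provides this. The charts we use
are Sbierski's, and so is the principle of comparing their diamonds with those of
the spacetime \cite{Sbi18a,Sbi18b}. The outcome is a {\it window}: a one-sided
neighborhood of a hypersurface of $\X$, embedded in $M$ in such a way that the
hypersurface lies outside $M$ (Definition \ref{def:window}).

\begin{theo}\label{theo:rigid}
Let $M$ be a globally hyperbolic spacetime of constant curvature $\kappa$, of any
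dimension $n+1\geq3$. The following are equivalent:
\begin{enumerate}[(i)]
\item $M$ has a continuous extension;
\item $M$ has an isometric window, past or future;
\item $M$ has an extension of constant curvature $\kappa$, hence an analytic one.
\end{enumerate}
\end{theo}

The second step, in section \ref{sec:lam}, decides which spacetimes of
$\M_\kappa(\Sigma)$ have a window. A closed leaf gives the classical extension of
Misner type. If the lamination is non-zero and has no closed leaf, recurrence
keeps a window away from the initial singularity. The window then contains curves
of bounded length which cross an unbounded amount of the lamination, and this is
impossible. In the third step, section \ref{sec:hol}, we observe that a closed
leaf imposes a non-trivial equation on the holonomy, which yields genericity.

The construction of windows is conformally invariant. This gives a complement,
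which also covers the zero lamination.

\begin{theo}\label{theo:flrw}
Let $(S,h)$ be a complete hyperbolic manifold of finite volume and dimension
$n\geq2$. Let $a$ be a smooth positive function on an interval $(t_0,t_1)$ such
that $\int\dd t/a$ diverges at $t_0$. Then no continuous extension of
\[ \big((t_0,t_1)\times S,\ -\dd t^2+a(t)^2h\big) \]
has a past boundary point. For $a(t)=t$ on $(0,+\infty)$, this spacetime is
$C^0$-inextendible.
\end{theo}

Thus the extensions of Galloway and Ling have no counterpart when space is
compact. For $n=2$, $a(t)=t$ and $S$ with cusps, the spacetime is the regular part
of one of the spacetimes of \cite{Bru21}: one can add singular BTZ lines to it,
but no point at which the metric is continuous.

\subsection{Preliminaries}

We first record two elementary properties of developing maps, of a kind familiar
since \cite{Mes07}. We then recall the charts adapted to the boundary of an
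extension.

\subsubsection*{Developing pasts and diamonds}

The space $\X$ is conformal to an open subset of
$(\RR\times\mathbb S^n,-\dd t^2+g_{\mathbb S^n})$, in such a way that
$(t,x)\leq(t',x')$ if and only if $t'-t\geq d(x,x')$, and $(t,x)\ll(t',x')$ if and
only if $t'-t>d(x,x')$. Its lightlike geodesics project to open arcs of length
$\pi$ of great circles. Hence $\X$ is strongly causal, the relation $\leq$ is
closed, and no two points of a lightlike geodesic are chronologically related. By
strong causality, a causal curve which stays in a compact set has endpoints.

From now on, conformal maps are local diffeomorphisms and preserve the time
orientation. The same goes for local isometries.

\begin{lem}\label{lem:diamond}
Let $N$ be a globally hyperbolic spacetime, let $\D:N\to\X$ be conformal and let
$z\ll y$ in $N$. Then
\[ \D\big(I^+(z)\cap I^-(y)\big)=I^+(\D z)\cap I^-(\D y). \]
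\end{lem}
\begin{proof}
Let $\Delta$ be the right-hand side. It is connected. Indeed, if $U\subset
I^-(\D y)$ is a convex neighborhood of $\D z$, each point of $\Delta$ is joined
within $\Delta$ to the future of $\D z$ in $U$, which is a connected subset of
$\Delta$.

The left-hand side is a non-empty open subset of $\Delta$, so it suffices to show
that it is closed in $\Delta$. Since $J^+(z)\cap J^-(y)$ is compact, a point of
$\Delta$ in its closure is of the form $\D x$ with $z\leq x\leq y$. If
$x\notin I^+(z)$, then $x=z$ or a lightlike geodesic joins $z$ to $x$. The same
then holds for $\D z$ and $\D x$, which contradicts $\D z\ll\D x$. So $z\ll x$,
and in the same way $x\ll y$.
\end{proof}

\begin{lem}\label{lem:past}
Let $N$ be a globally hyperbolic spacetime and $\D:N\to\X$ a local isometry. Let
$y\in N$ be such that all future timelike curves ending at $y$ have length at most
$1$. Then $\D$ is injective on $I^-(y)$, and $\D(I^-(y'))$ is relatively compact
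for every $y'\ll y$.
\end{lem}
\begin{proof}
Put $q=\D y$. By global hyperbolicity each $z\in I^-(y)$ is $\exp_y(v)$ for a past
timelike vector $v$ of length at most $1$, and $\D z=\exp_q(\dd\D(v))$. By
\eqref{eq:geod}, $\exp_q$ is injective on such vectors. This proves the first
claim.

Let $z\ll y'$. Write $\D z=\exp_q(tu)$ and $\D y'=\exp_q(t'u')$, with $u,u'$ unit
past timelike and $t,t'\in(0,1]$. A timelike geodesic joins $z$ to $y'$, so in the
linear model the vector $\D z-\D y'$ has non-positive square. By \eqref{eq:geod}
this reads
\[ 2\,\sk(t)\,\sk(t')\,|\langle u,u'\rangle|\leq
   \sk(t)^2+\sk(t')^2-\kappa\big(\ck(t)-\ck(t')\big)^2 . \]
The right-hand side is bounded, $t'$ and $u'$ are fixed, and $\sk(t)\geq t/2$.
Hence $\langle tu,u'\rangle$ is bounded, and the timelike vector $tu$ stays in a
bounded subset of $T_q\X$.
\end{proof}

\subsubsection*{Boundary charts}

Let $M\subset M'$ be a continuous extension. A point $o\in M'\setminus M$ is a
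{\it past boundary point} if there is a smooth timelike curve $c:[0,1]\to M'$ with
$c(0)=o$ whose restriction to $(0,1]$ is a future curve of $M$. Future boundary
points are defined by reversing time. In a chart we write $x=(x_0,\bar x)$, and
$e_0$ is the first vector of the canonical basis.

\begin{prop}[{Sbierski \cite[Section 2]{Sbi18b}}]\label{prop:chart}
Let $M\subset M'$ be a continuous extension of a globally hyperbolic spacetime.
Then $M'$ contains a past or a future boundary point.

If $o$ is a past boundary point and $\delta>0$, there are a chart
$R=(-\varepsilon_0,\varepsilon_0)\times(-\varepsilon_1,\varepsilon_1)^n$ of $M'$
centered at $o$ and a Lipschitz function
$f:(-\varepsilon_1,\varepsilon_1)^n\to(-\varepsilon_0,\varepsilon_0)$ with $f(0)=0$
such that:
\begin{itemize}
\item the coefficients of the metric are within $\delta$ of those of Minkowski
space;
\item $R^+:=\{x_0>f(\bar x)\}$ is contained in $M$, and $e_0$ is future directed
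on $R^+$;
\item the graph of $f$ is disjoint from $M$.
\end{itemize}
\end{prop}

\section{The boundary of a continuous extension}\label{sec:windows}

The purpose of this section is to replace an unknown continuous extension by the
following object, in which only $M$ and the model space appear.

\begin{defi}[Window]\label{def:window}
A past window of a spacetime $M$ consists of:
\begin{itemize}
\item an open set $W\subset\X$ with coordinates $(t,x)\in(-\delta,\delta)\times\BB$,
where $\BB$ is an open ball about $0$ in $\RR^n$ and $\partial_t$ is future timelike;
\item a continuous function $\varphi:\BB\to(-\delta,\delta)$ with $\varphi(0)=0$,
such that future timelike curves of $W$ which start in $W^+:=\{t>\varphi(x)\}$
stay in $W^+$;
\item an injective conformal map $G:W^+\to M$;
\end{itemize}
subject to the condition
\begin{equation}\tag{$\ast$}\label{eq:window}
\begin{gathered}
\text{if $w_k\in W^+$ converges to $w\in W$ and $G(w_k)$ converges in $M$,}\\
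\text{then $w\in W^+$.}
\end{gathered}
\end{equation}
The point $(0,0)$ is the center of the window. The window is isometric if $G$ is.
Future windows are defined by reversing time.
\end{defi}

\begin{remark}\label{rem:complete}
A spacetime whose timelike geodesics are future complete has no isometric future
window. Indeed, take a short timelike geodesic ending at the center and remove its
endpoint. By \eqref{eq:window}, its image under $G$ is future inextendible, and it
has finite length.
\end{remark}

\subsection{Recovering a boundary point from its future}\label{sec:recover}

In this subsection $M$ is any globally hyperbolic spacetime and $M\subset M'$ is a
continuous extension with a past boundary point. Take a chart $R$ as in Proposition
\ref{prop:chart}, with $\delta$ so small that all vectors with $v_0>2|\bar v|$ are
timelike and that all future causal vectors of $R^+$ lie in the closed convex cone
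\[ C:=\{v_0\geq|\bar v|/2\}. \]
Note that $C\cap(-C)=\{0\}$. We write $\overline{R^+}=\{x_0\geq f(\bar x)\}$.

\begin{remark}\label{rem:vertical}
Let $z\in\overline{R^+}$ and $s>0$ with $z+se_0\in R$. Every $z'\in R^+$ close
enough to $z$ is joined to $z+se_0$ by a future timelike curve of $R^+$ close to
the segment $[z,z+se_0]$. It suffices to go vertically to $z'+\frac s2e_0$ and
then straight to $z+se_0$.
\end{remark}

Choose $\eta>0$ so small that the lens $L:=\{|x_0|+|\bar x|/4<\eta\}$ is relatively
compact in $R$ and that causal curves of $L\cap R^+$ have length at most $1$. The
latter is possible because their length is at most a constant times the variation
of $x_0$. Put $y:=\frac\eta2e_0$, let $N$ be the connected component of $y$ in
$L\cap R^+$, and let
\[ P:=I^-_N(y). \]
The set $P$ contains $te_0$ for $0<t<\eta/2$.

\begin{lem}\label{lem:lens}
The spacetime $N$ is globally hyperbolic.
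\end{lem}
\begin{proof}
As an open subset of $M$ it is strongly causal. It is then enough to show that its
causal diamonds are relatively compact \cite[Lemma 4.29]{BEE96}. The functions
$h_\pm=x_0\pm|\bar x|/4$ increase along curves directed by $C$, and
$L=\{h_+<\eta,\ h_->-\eta\}$. For $z,z'\in N$, the diamond $J_N^+(z)\cap J_N^-(z')$
is thus contained in
\[ K:=\{h_-\geq h_-(z),\ h_+\leq h_+(z')\}\cap\overline{R^+}\cap J^+_M(z)\cap J^-_M(z'). \]
The first set is a compact subset of $L$, and $J^+_M(z)\cap J^-_M(z')$ is compact,
hence closed in $M'$. So $K$ is compact. Being contained in $M$, it misses the
graph of $f$. Therefore $K\subset L\cap R^+$, and $K\cap N$ is compact.
\end{proof}

We can now state the central result of this section. The point $p$ below plays the
role of Brunswic's infimum.

\begin{prop}\label{prop:window}
Let $\D:N\to\X$ be conformal and injective on $P$. Assume that $\D(te_0)$ has a
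limit $p\in\X$ as $t\to0^+$. Then $M$ has a past window centered at $p$, with
$W^+=W\cap\D(P)$ and $G$ the restriction of $(\D_{|P})^{-1}$.
\end{prop}
\begin{proof}
Put $Q=\D(P)$ and $q=\D y$, and let $G:Q\to P$ be the inverse of $\D_{|P}$. By
Remark \ref{rem:vertical} there is $\varrho>0$ such that every point of $R^+$ of
Euclidean norm less than $3\varrho$ belongs to $P$. We take $\varrho$ small enough
for the ball of radius $3\varrho$ to lie in $L$. Let $Z$ be the closed ball of
radius $\varrho$ about the origin.

\medskip\noindent
\underline{Claim 1}: $Q=I^+(Q)\cap I^-(q)$. Moreover, if $z,z'\in P$ and
$\D z\ll\D z'$ in $\X$, then $z'-z\in C$.

The set $Q$ is open and contained in $I^-(q)$, which gives one inclusion. The other
follows from Lemmas \ref{lem:diamond} and \ref{lem:lens}. Consequently a future
timelike curve from $\D z$ to $\D z'$ stays in $Q$. Its image under $G$ is a future
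timelike curve of $R^+$ from $z$ to $z'$, and its velocity lies in $C$.

\medskip\noindent
\underline{Claim 2}: if $z_k\in Z\cap R^+$ and $\D z_k\to p$, then $z_k\to0$.

By compactness we may assume that $z_k\to z\in Z\cap\overline{R^+}$. Let
$0<s<\varrho$. The points $se_0$ and $z+se_0$ belong to $P$.

Since $\leq$ is closed in $\X$, we have $p\leq\D(\frac s2e_0)\ll\D(se_0)$. Hence
$\D z_k\ll\D(se_0)$ for large $k$, and $se_0-z_k\in C$ by Claim 1. Letting
$k\to\infty$ and then $s\to0$, we get $-z\in C$.

By Remark \ref{rem:vertical}, $z_k\ll z+\frac s2e_0$ in $N$ for large $k$. In the
limit, $p\leq\D(z+\frac s2e_0)\ll\D(z+se_0)$. Hence $\D(te_0)\ll\D(z+se_0)$ for
small $t$, and $z+se_0-te_0\in C$ by Claim 1. Letting $t\to0$ and then $s\to0$, we
get $z\in C$. Therefore $z=0$.

\medskip\noindent
\underline{Claim 3}: there are arbitrarily small neighborhoods $W$ of $p$ such
that $W$ and $W^+:=W\cap Q$ have the form required by Definition \ref{def:window}.

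The point $p$ is in the closure of $Q$. It is not in $Q$, for otherwise
$te_0=G(\D(te_0))$ would converge to a point of $P$. As $p\ll q$, Claim 1 shows
that $Q$ coincides near $p$ with the future set $I^+(Q)$, and $p$ lies on the
boundary of that set. Such a boundary is an achronal topological hypersurface. In
coordinates with $\partial_t$ future timelike it is locally the graph of a
continuous function, with the future set above it \cite[Chapter 14]{ON83}.

\medskip\noindent
\underline{Claim 4}: condition \eqref{eq:window} holds if $W$ is small enough.

By Claim 2 we may choose $W$ disjoint from $\D(\partial Z\cap R^+)$. The connected
set $G(W^+)$ then misses $\partial Z$, and it contains $te_0$ for small $t$. So it
is contained in $Z$. Let $w_k\in W^+$ converge to $w\in W$, and suppose that
$G(w_k)$ converges to $z\in M$. The set $Z\cap\overline{R^+}$ is compact, hence
closed in $M'$, so it contains $z$. As the graph of $f$ is disjoint from $M$, we get
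$z\in Z\cap R^+\subset P$. Therefore $w=\D z$ belongs to $W\cap Q=W^+$.
\end{proof}

\subsection{Gluing and proof of Theorem \ref{theo:rigid}}

\begin{lem}\label{lem:glue}
A spacetime $M$ of constant curvature $\kappa$ with an isometric past window has an
extension of constant curvature $\kappa$ with a past boundary point.
\end{lem}
\begin{proof}
Glue $W$ to $M$ by identifying $w\in W^+$ with $G(w)$. If $w\in W$ and $m\in M$ have
no disjoint neighborhoods in the quotient, there is a sequence $w_k\in W^+$ with
$w_k\to w$ and $G(w_k)\to m$. By \eqref{eq:window}, $w\in W^+$, and then $m=G(w)$.
So the quotient is Hausdorff. It is connected and second countable, and the metrics
of $M$ and $W$ agree on the overlap. The center of the window is not in $M$, and the
vertical line above it shows that it is a past boundary point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:rigid}]
The implication $(iii)\Rightarrow(i)$ is clear, and $(ii)\Rightarrow(iii)$ is Lemma
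\ref{lem:glue}. Assume $(i)$. By Proposition \ref{prop:chart}, after reversing time
if necessary, there is a past boundary point. We use the notation of section
\ref{sec:recover}. The open set $R^+$ is simply connected and has constant curvature,
so there is a local isometry $\D:R^+\to\X$. By Lemma \ref{lem:lens} and the choice of
$\eta$, Lemma \ref{lem:past} applies to $N$ and $y$. It shows that $\D$ is injective
on $P$ and that the timelike curve $\D(te_0)$, $0<t<\eta/4$, stays in a compact set.
This curve therefore has a limit as $t\to0^+$, and Proposition \ref{prop:window} gives
an isometric window.
\end{proof}

\subsection{A complement on Friedmann spacetimes}

\begin{proof}[Proof of Theorem \ref{theo:flrw}]
Call the spacetime $M$; it is globally hyperbolic because $S$ is complete. Write
$S=\Gamma\backslash\HH^n$, where $\HH^n\subset\RR^{1,n}$ is the future unit
hyperboloid, and let $\chi$ be a primitive of $1/a$. The map
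\[ E:\widetilde M=(t_0,t_1)\times\HH^n\longrightarrow\RR^{1,n},\qquad
   E(t,u)=e^{\chi(t)}u \]
is conformal, injective and $\Gamma$-equivariant. Since $\chi\to-\infty$ at $t_0$,
its image $\Omega$ is the set of future timelike vectors of length less than some
$b\in(0,+\infty]$. Let $\pi:\Omega\to M$ be the covering map.

Suppose that a continuous extension has a past boundary point. Lift the inclusion
of $R^+$ in $M$ to an injective conformal map $\D:R^+\to\Omega$. The curve
$\D(te_0)$, $0<t<\eta/2$, stays in the compact set $J^+(0)\cap J^-(\D y)$, so it has
a limit $p$. Proposition \ref{prop:window} gives a window centered at $p$ with
$W^+\subset\Omega$ and $G=\pi_{|W^+}$. By \eqref{eq:window}, $W^+$ is closed in
$W\cap\Omega$. In particular $p\notin\Omega$, and as $p\in J^+(0)\cap J^-(\D y)$,
the point $p$ lies on the light cone $\partial I^+(0)$.

Let $U\subset W$ be a convex open neighborhood of $p$, so small that
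$U\cap I^+(0)\subset\Omega$. The set $U\cap W^+$ is non-empty, open and closed in the
convex set $U\cap I^+(0)$, hence equal to it. So $\pi$ is injective on $U\cap I^+(0)$.

Choose a ball $\BB'\subset\RR^n$ about the spatial part of $p$ such that, for all
small $\varepsilon>0$, the set
\[ H_\varepsilon=\big\{(\sqrt{\varepsilon^2+|x|^2},\,x)\ :\ x\in\BB'\big\} \]
is contained in $U$. Then $\varepsilon^{-1}H_\varepsilon\subset\HH^n$ projects
injectively to $S$, so that
\[ \mathrm{Vol}(S)\geq\mathrm{Vol}(\varepsilon^{-1}H_\varepsilon)
   =\varepsilon^{1-n}\int_{\BB'}\frac{\dd x}{\sqrt{\varepsilon^2+|x|^2}} . \]
As $n\geq2$, the right-hand side tends to infinity when $\varepsilon\to0$, a
contradiction.

When $a(t)=t$, the spacetime is flat and its timelike geodesics are future complete.
It has no isometric future window by Remark \ref{rem:complete}, and no isometric
past window by Lemma \ref{lem:glue} and what precedes. Theorem \ref{theo:rigid}
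concludes.
\end{proof}

\section{The windows of a Cauchy-compact Cauchy-maximal spacetime}\label{sec:lam}

From now on $n=2$, the surface $\Sigma$ is closed and oriented of genus at least
two, and $M\in\M_\kappa(\Sigma)$. We denote by $S=\Gamma\backslash\HH^2$ the
hyperbolic surface attached to $M$ and by $\lambda$ the past lamination, as well as
its lift to $\HH^2$. Our aim is to show that $M$ can be extended to the past exactly
when $\lambda$ has a closed leaf.

\subsection{Cosmological time and laminations}

Leaves are always leaves of the support of $\lambda$, and a {\it gap} is a component
of the complement of the support in $\HH^2$. We write $\lambda[y,y']$ for the
transverse measure of the geodesic segment from $y$ to $y'$. We use the following
standard facts \cite{Bon01}.
\begin{itemize}
\item The atoms of $\lambda$ are exactly its closed leaves in $S$.
\item Every half-leaf in $S$ accumulates on each point of the leaf containing it.
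\item If $\lambda\neq0$, some closed geodesic has positive transverse measure.
\item Weighted simple closed geodesics are dense among measured laminations.
\end{itemize}

The {\it cosmological time} $\tau(m)$ is the supremum of the lengths of the future
timelike curves ending at $m$. Put $\tau_\kappa=+\infty$ if $\kappa\geq0$ and
$\tau_{-1}=\pi/2$. Fix a point $e\in\X$ and view $\HH^2$ as the set of future unit
vectors of $T_e\X$. The next statement gathers what we need from the classification.

\begin{prop}[\cite{Mes07,Sca99,BB09a,BB09b}]\label{prop:structure}\
\begin{enumerate}[(i)]
\item The function $\tau$ is finite, positive and continuous. It increases along
future timelike curves and tends to $0$ along past inextendible ones. On
$\{\tau<\tau_\kappa\}$ it is $C^1$ with timelike gradient.
\item If $\lambda=0$, the metric of $M$ is $-\dd\tau^2+\sk(\tau)^2h$, where $h$ is the
metric of $S$ and $\tau$ runs over $(0,+\infty)$, or over $(0,\pi)$ if $\kappa=-1$.
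\item If $\lambda$ has a closed leaf of length $l$ and weight $\omega$, then $M$
contains an open set isometric to $(0,\tau_\kappa)\times\RR/l\ZZ\times(0,\omega)$ with
the metric
\begin{equation}\label{eq:misner}
 -\dd\tau^2+\sk(\tau)^2\,\dd\theta^2+\ck(\tau)^2\,\dd\zeta^2 ,
\end{equation}
the first coordinate being the cosmological time. The circles of this product are
homotopic to the leaf, and their holonomy is a boost fixing a spacelike geodesic
pointwise.
\item If $\lambda$ has no closed leaf, the subset $\{\tau<\tau_\kappa\}$ of
$\widetilde M$ is homeomorphic to $\HH^2\times(0,\tau_\kappa)$, in such a way that
the second coordinate is $\tau$ and $\Gamma$ acts by $\gamma(y,\tau)=(\gamma y,\tau)$.
On this subset the developing map is
\begin{equation}\label{eq:dev}
 \D(y,\tau)=\beta(y)\exp_e(\tau y),
\end{equation}
where $\beta:\HH^2\to\mathrm{Isom}_0(\X)$ is continuous, and constant on each leaf and
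on each gap.
\item In the situation of (iv), every $C^1$ curve of the level $\{\tau=\varepsilon\}$
from $(y,\varepsilon)$ to $(y',\varepsilon)$ has length at least
$\ck(\varepsilon)\,\lambda[y,y']$.
\end{enumerate}
\end{prop}

In the language of \cite{BB09a}, $y$ is the Gauss map. For $\kappa=0$, $\beta(y)$ is
the translation by the $\lambda$-integral of the unit normals of the leaves crossed on
the way from a base point to $y$. The level $\{\tau=\varepsilon\}$ is then the
grafting of $\HH^2$ along $\lambda/\varepsilon$, scaled by $\varepsilon$, whence (v).
For $\kappa=\pm1$, $\beta$ is the bending cocycle, lifted to the universal cover if
$\kappa=-1$. The canonical rescaling identifies the level $\{\tau=\varepsilon\}$ with
the level $\sk(\varepsilon)/\ck(\varepsilon)$ of the flat spacetime, scaled by
$\ck(\varepsilon)$.

\subsection{Laminations with a closed leaf}

The following construction is the usual extension of Misner space. We include it for
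completeness.

\begin{prop}\label{prop:closed}
If $\lambda$ has a closed leaf, then $M$ has an analytic extension.
\end{prop}
\begin{proof}
On the open set of Proposition \ref{prop:structure}(iii), put
\[ u=\int_0^\tau\sk(t)\,\dd t,\qquad \vartheta=\theta+\int_1^\tau\frac{\dd t}{\sk(t)} . \]
Then $\sk(\tau)^2=2u+\kappa u^2$ and $\ck(\tau)=1+\kappa u$, so \eqref{eq:misner}
becomes
\[ -2\,\dd u\,\dd\vartheta+(2u+\kappa u^2)\,\dd\vartheta^2+(1+\kappa u)^2\,\dd\zeta^2 . \]
This is an analytic Lorentzian metric on
$(-\frac14,\frac14)\times\RR/l\ZZ\times(0,\omega)$. Glue this manifold to $M$ along
$\{u>0\}$. A sequence with $u\to0^+$ satisfies $\tau\to0$, so it has no limit in $M$.
The result is therefore Hausdorff.
\end{proof}

\subsection{Laminations without closed leaves}

\begin{prop}\label{prop:nowindow}
If $\lambda$ has no closed leaf, then $M$ has no isometric past window.
\end{prop}

For $\lambda=0$ this follows from Proposition \ref{prop:structure}(ii), Lemma
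\ref{lem:glue} and Theorem \ref{theo:flrw}. In the rest of this subsection we assume
that $\lambda$ is non-zero without closed leaves and that $(W,\varphi,G)$ is an
isometric past window with center $p$. We shall reach a contradiction after two
lemmas.

As $W^+$ is simply connected, $G$ lifts to $\widetilde G:W^+\to\widetilde M$. The local
isometry $\D\circ\widetilde G$ is the restriction of an isometry of $\X$. Moving the
window by this isometry, we may assume that $\D\circ\widetilde G$ is the identity. The
set $V:=\widetilde G(W^+)$ has two properties.
\begin{enumerate}
\item[(V1)] $\gamma V\cap V=\emptyset$ for all $\gamma\in\Gamma\setminus\{1\}$, because
$G$ is injective.
\item[(V2)] $V$ is a connected component of $\D^{-1}(W)$. Indeed it is open and
connected, and it is closed in $\D^{-1}(W)$ by \eqref{eq:window}.
\end{enumerate}
By \eqref{eq:window}, the vertical lines of $W^+$ are sent to past inextendible curves.
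So $\tau\circ\widetilde G$ decreases to $0$ along each of them. Choose $q'\ll q$ on the
image of the vertical line above $p$, with $\tau(q)\leq1$.

By a {\it box} we mean a compact neighborhood
$W_1=[-\delta_1,\delta_1]\times\overline{\BB}_1\subset W$ of $p$, with $\BB_1$ a ball about
$0$ and $|\varphi|<\delta_1$ on $\overline{\BB}_1$. Boxes form a basis of neighborhoods of
$p$, and the set $V_1:=\widetilde G(W_1\cap W^+)$ is connected. A small enough box lies in
the past, within $W$, of any given point of the vertical line above $p$. Two things
follow. First, $\tau\circ\widetilde G(w)\to0$ when $w\to p$. Second, we can fix a box
$W_1$ such that
\[ V_1\subset I^-(q'). \]
In particular $\tau<1$ on $V_1$, and we may use the coordinates $(y,\tau)$ there. By
\eqref{eq:dev}, $\D$ extends continuously to $\HH^2\times[0,\tau_\kappa)$, with
\[ \D(y,0)=r(y):=\beta(y)\,e . \]

\begin{lem}\label{lem:escape}
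For every compact set $K\subset\HH^2$ there is $\varepsilon>0$ such that $V_1$ is
disjoint from $K\times(0,\varepsilon)$.
\end{lem}
\begin{proof}
Otherwise there are points $(y_k,\tau_k)\in V_1$ with $y_k\to y\in\HH^2$ and
$\tau_k\to0$. Then $r(y)\in W_1\subset W$. Let $O$ be the connected component of $y$ in
the open set $r^{-1}(W)$. The map $r$ is constant on leaves and on closures of gaps.
Since $\lambda\neq0$, every gap is bounded by a leaf. Hence $O$ contains a whole leaf
$\ell$.

By recurrence, some points going to infinity along $\ell$ have translates under $\Gamma$
which converge to a point of $\ell$. As $O$ is open, we obtain $y'\in\ell$ and
$\gamma\neq1$ with $\gamma y'\in O$. Let $K'\subset O$ be a compact connected neighborhood
of $y$ containing $y'$ and $\gamma y'$. For small $\varepsilon$, the connected set
$K'\times(0,\varepsilon)$ is contained in $\D^{-1}(W)$, and it contains $(y_k,\tau_k)$ for
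large $k$. By (V2) it is contained in $V$. Thus $V$ contains both $(y',\varepsilon/2)$ and
its image under $\gamma$, which contradicts (V1).
\end{proof}

Call $\xi\in\partial\HH^2$ {\it accessible} if there is a continuous path
$[0,1)\to V_1$ along which $\tau\to0$ and $y\to\xi$.

\begin{lem}\label{lem:two}
At least two points of $\partial\HH^2$ are accessible.
\end{lem}
\begin{proof}
Suppose that no point other than some $\xi_0\in\partial\HH^2$ is accessible. For a box
$W_2\subset W_1$, let $Y(W_2)\subset\HH^2$ be the projection of
$\widetilde G(\mathrm{Int}(W_2)\cap W^+)$. It is open and connected.

\medskip\noindent
\underline{Case 1}: for some box $W_2$, the set $Y(W_2)$ meets no leaf.

Then $Y(W_2)$ lies in a gap, on which $\beta$ has a constant value $\beta_0$. Let $w$ be a
point of the graph of $\varphi$ interior to $W_2$. Along the vertical line which descends to
$w$, we have $\tau\to0$ and $\exp_e(\tau y)\to\beta_0^{-1}w$. By \eqref{eq:geod}, read in the
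linear model, $\sk(\tau)y$ converges, hence so does $\tau y$. Its limit $v$ is zero or
future lightlike, and $w=\beta_0\exp_e(v)$. If $v\neq0$, its direction is accessible, so
it is $\xi_0$. An open piece of the graph of $\varphi$ is thus contained in a single
lightlike ray. This is absurd, since the graph is a surface.

\medskip\noindent
\underline{Case 2}: for every box $W_2$, the set $Y(W_2)$ meets a leaf.

Being open, it then meets a set of leaves of positive measure. On the other hand, the
leaves ending at $\xi_0$ have measure zero. Indeed, those which lie between two given
such leaves all cross arbitrarily short segments, and short segments have uniformly
small measure because $S$ is compact and $\lambda$ has no atom. We can therefore choose
$(y_k,\tau_k)\in V_1$ with $\D(y_k,\tau_k)\to p$, such that $y_k$ lies on a leaf $\ell_k$
which does not end at $\xi_0$. Note that $\tau_k\to0$.

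Put $r_k=r(y_k)$, let $A_k:T_e\X\to T_{r_k}\X$ be the differential of $\beta(y_k)$, and let
$v_k=\tau_kA_ky_k$. By \eqref{eq:dev},
\begin{equation}\label{eq:leaf}
 \D(y,\tau)=\exp_{r_k}(\tau A_ky)\qquad\text{for all } y\in\ell_k .
\end{equation}
The timelike segment $\{y_k\}\times(0,\tau_k]$ lies in $I^-(q')$. By Lemma \ref{lem:past},
applied to $\widetilde M$ and $q$, the geodesics $\exp_{r_k}(sv_k)$, $0\leq s\leq1$, all lie
in one compact subset of $\X$. After extraction, $r_k$ converges. In a continuous
orthonormal frame field near the limit, write
\[ v_k=a_k(1,u_k),\qquad a_k>0,\quad u_k\in\RR^2,\quad a_k^2(1-|u_k|^2)=\tau_k^2 . \]
The sequence $(a_k)$ is bounded. Otherwise a limit of the vectors $(1,u_k)$ would generate
a complete causal geodesic ray contained in a compact set.

In this frame, the directions of $A_k\ell_k$ form a chord of the unit disc through $u_k$.
Let $u_k^+$ and $u_k^-$ be its endpoints, $u_k^+$ being the nearer to $u_k$. For $u$ on the
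chord,
\[ 1-|u|^2=|u-u_k^+|\,|u-u_k^-| . \]
Hence $a_k|u_k-u_k^+|\leq\tau_k$. Moreover, as $u$ moves from $u_k$ to $u_k^+$, the
Lorentzian length of $a_k(1,u)$ decreases from $\tau_k$ to $0$. Writing
$a_k(1,u)=\tau A_ky$, we obtain a path in $\ell_k\times(0,\tau_k]$ which starts at
$(y_k,\tau_k)$, and along which $\tau\to0$ and $y$ tends to an endpoint of $\ell_k$.

The vectors $a_k(1,u)$ stay in a compact subset of $T\X$ and are within $\tau_k$ of $v_k$.
By \eqref{eq:leaf} and the continuity of the exponential map, the developed images of these
paths converge uniformly to $p$. For large $k$ they lie in $W_1$, so the paths lie in $V_1$
by (V2). An endpoint of $\ell_k$ is thus accessible, and it is not $\xi_0$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nowindow}]
Let $\xi_1\neq\xi_2$ be accessible. By the intermediate value theorem, for all small
$\varepsilon$ there are points $(y_i(\varepsilon),\varepsilon)\in V_1$, $i=1,2$, with
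$y_i(\varepsilon)\to\xi_i$ as $\varepsilon\to0$.

\medskip\noindent
\underline{Step 1}: these two points are joined by a curve $c_\varepsilon$ of
$V_1\cap\{\tau=\varepsilon\}$ whose length is bounded independently of $\varepsilon$.

Let $\varepsilon$ be less than the minimum of $\tau\circ\widetilde G$ on the top
$\{\delta_1\}\times\overline{\BB}_1$ of the box. Each vertical line of $W_1\cap W^+$ then
meets the level $\varepsilon$ exactly once. By Proposition \ref{prop:structure}(i), this
level is a spacelike $C^1$ graph over $\overline{\BB}_1$. Let $c_\varepsilon$ be the curve of
this graph lying over a straight segment. As $\partial_t$ is timelike on the compact set
$W_1$, the spacelike vectors $(\dot t,\dot x)$ there satisfy $|\dot t|\leq C_1|\dot x|$ for a
constant $C_1$. The length of $c_\varepsilon$ is thus at most a constant $C_2$.

\medskip
Let $\bar c_\varepsilon$ be the projection of $c_\varepsilon$ to $\HH^2$. Proposition
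\ref{prop:structure}(v) gives
\begin{equation}\label{eq:bound}
 \lambda[y,y']\leq C_2/\ck(\varepsilon)\leq 2C_2\qquad\text{for all }y,y'\in\bar c_\varepsilon .
\end{equation}
By Lemma \ref{lem:escape}, $\bar c_\varepsilon$ avoids any given compact set once
$\varepsilon$ is small.

\medskip\noindent
\underline{Step 2}: the bound \eqref{eq:bound} fails for small $\varepsilon$.

The points $\xi_1,\xi_2$ cut $\partial\HH^2$ into two open arcs $J$ and $J'$. Take a closed
geodesic of $S$ of positive transverse measure. It has a lift $\alpha$ with both endpoints in
$J$. To find one, apply to any lift a high power of an element of $\Gamma$ whose attracting
point is in $J$ and whose repelling point is not an endpoint of that lift. In the same way
there is a lift $\alpha'$ with both endpoints in $J'$. Cut $\alpha$ and $\alpha'$ into two rays
each, and join the two cut points by a segment $\sigma$.

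The union of $\sigma$, of a ray of $\alpha$ and of a ray of $\alpha'$ is a path from $J$ to
$J'$. It separates $\xi_1$ from $\xi_2$ in the closed disc, so it meets $\bar c_\varepsilon$ for
small $\varepsilon$. This holds for each of the four choices of rays, while
$\bar c_\varepsilon$ avoids $\sigma$. Therefore $\bar c_\varepsilon$ meets both rays of $\alpha$ or
both rays of $\alpha'$, at points $y$ and $y'$. These points leave every compact set as
$\varepsilon\to0$, so the segment $[y,y']$ covers the closed geodesic an unbounded number of
times. Hence $\lambda[y,y']\to+\infty$, which contradicts \eqref{eq:bound}.
\end{proof}

\section{The holonomy of an extendible spacetime}\label{sec:hol}

Let $\gamma\in\pi_1(\Sigma)$ be represented by an essential simple closed curve. To the holonomy
$\rho$ of a spacetime of $\M_\kappa(\Sigma)$ we associate a real number $F_\gamma(\rho)$ as follows.
\begin{itemize}
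\item If $\kappa=0$, the linear part of $\rho(\gamma)$ is hyperbolic. Let $F_\gamma(\rho)$ be the
Margulis invariant of $\rho(\gamma)$, that is, its signed displacement along its invariant
spacelike line.
\item If $\kappa=1$, $\rho$ takes values in $\mathrm{PSL}_2(\mathbb C)$. Let
$F_\gamma(\rho)=\operatorname{Im}\tr^2\rho(\gamma)$.
\item If $\kappa=-1$, $\rho$ is a pair $(\rho_L,\rho_R)$ of Fuchsian representations. Let
$F_\gamma(\rho)=\tr^2\rho_L(\gamma)-\tr^2\rho_R(\gamma)$.
\end{itemize}
In each case $F_\gamma$ is continuous in $\rho$ and vanishes when $\rho(\gamma)$ is a boost fixing
a spacelike geodesic pointwise. Its vanishing is unaffected by conjugation and by time reversal.
Let $Z_\gamma\subset\M_\kappa(\Sigma)$ be its zero set. By Proposition \ref{prop:structure}(iii), a
spacetime belongs to $Z_\gamma$ as soon as $\gamma$ is a closed leaf of one of its laminations.

\begin{lem}\label{lem:analytic}
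The set $Z_\gamma$ is a proper closed analytic subset of the connected analytic manifold
$\M_\kappa(\Sigma)$.
\end{lem}
\begin{proof}
The function $F_\gamma$ is analytic, so we only have to see that it does not vanish identically.
The length of $\gamma$ is a non-constant function on $\Teich(\Sigma)$, being a Fenchel--Nielsen
coordinate. This settles the case $\kappa=-1$. For $\kappa=0$, $F_\gamma$ is a non-zero multiple of
the differential of this length \cite{GM00}. For $\kappa=1$, the function $\tr^2\rho(\gamma)$ is
holomorphic on the space of projective structures and non-constant on the Fuchsian ones, so it
cannot be real everywhere.
\end{proof}

\begin{lem}\label{lem:data}
The set $\I_\gamma$ of initial data whose maximal development belongs to $Z_\gamma$, up to time
reversal, is closed and nowhere dense in $\I_\kappa(\Sigma)$.
\end{lem}
\begin{proof}
Initial data determine a spacelike immersion $j$ of $\widetilde\Sigma$ in the model space,
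equivariant under the holonomy $\rho$ of their development. Along any path, the moving frame of
$j$ solves a linear differential equation whose coefficients depend continuously on the data. So
$\rho$, normalized at a base point, depends continuously on the data, and $\I_\gamma$ is closed.

Take data in $\I_\gamma$. By Lemma \ref{lem:analytic}, there are representations $\rho_k\to\rho$ with
$F_\gamma(\rho_k)\neq0$. By the Ehresmann--Thurston principle \cite[Section I.1.7]{CEG87}, applied to
a compact neighborhood of the Cauchy surface, there are $\rho_k$-equivariant maps $j_k$ which
converge to $j$ smoothly on compact sets. For large $k$ they are spacelike immersions. Their first
and second fundamental forms are initial data on $\Sigma$ with holonomy $\rho_k$. These lie outside
$\I_\gamma$ and converge to the given data.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}

It remains to put the three steps together.

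\begin{proof}[Proof of Theorem \ref{theo:main}]
(a) If a lamination of $M$ has a closed leaf, Proposition \ref{prop:closed}, applied to $M$ or to
its time reverse, gives an extension. Conversely, suppose that no lamination of $M$ has a closed
leaf. By Proposition \ref{prop:nowindow}, $M$ has no isometric past window. It has no isometric
future window either: this follows from Remark \ref{rem:complete} if $\kappa\geq0$, and from
Proposition \ref{prop:nowindow} applied to the time reverse of $M$ if $\kappa=-1$. By Theorem
\ref{theo:rigid}, $M$ is $C^0$-inextendible.

(b) By (a), the extendible spacetimes lie in the countable union of the sets $Z_\gamma$, to which
Lemma \ref{lem:analytic} applies. The map which sends $(S,\lambda)$ to the corresponding point of
$\M_\kappa(\Sigma)$ is continuous and onto. It is given by infinitesimal earthquakes for $\kappa=0$,
by grafting for $\kappa=1$, and by the left and right earthquakes for $\kappa=-1$
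\cite{Mes07,BB09b}. Since weighted simple closed geodesics are dense among measured laminations,
the extendible spacetimes are dense.

(c) The space $\I_\kappa(\Sigma)$ is closed in an open subset of a Fr\'echet space, so it is a Baire
space. By Lemma \ref{lem:data}, the complement of $\bigcup_\gamma\I_\gamma$ is a dense $G_\delta$. The
laminations of the development of data in this set have no closed leaf, so this development is
$C^0$-inextendible by (a).
\end{proof}

\end{document}
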